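\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Rp}{\R^n_+}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sA}{\mathsf A}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Lane-Emden equations in a half-space]{Liouville theorems for the $p$-Laplace and the parabolic\\ Lane-Emden equations in a half-space}
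\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The equation $-\Delta_pu=u^q$ is the basic model of a superlinear problem with nonlinear diffusion. For $p\ne2$, the nonexistence of bounded positive solutions in a half-space with zero boundary values has been known only below an exponent of Joseph-Lundgren type. We remove this restriction: for all $n\ge2$, $p>1$ and $q>p-1$, no positive solution is bounded on finite strips, and none is monotone in the normal direction.

This is deduced from a symmetry theorem. For every $p>1$ and every locally Lipschitz $f\ge0$, monotone solutions of $-\Delta_pu=f(u)$ are one-dimensional. There is no condition on the dimension, nor on the growth of $u$ or of $f$. We also show that $u_t-\Delta u=u^q$ has no positive monotone ancient solution in a half-space, hence no positive bounded entire solution, for any $q>1$.

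The proofs build on the recent idea of Li and Souplet of comparing with an affine interpolant on strips of increasing height. In the quasilinear case we apply it to a function of the Gauss map of the level sets, in place of the solution.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background}
The quasilinear Lane-Emden equation
\[
 -\Delta_pu=u^q,\qquad \Delta_pu=\dv(|\nabla u|^{p-2}\nabla u),\qquad p>1,\quad q>p-1,
\]
is the standard test case for the theory of superlinear problems with degenerate or singular diffusion. Rescaling large solutions near the boundary of a smooth domain leads to the problem
\begin{equation}\label{eq:LE}
 \begin{cases}
 -\Delta_pu=u^q&\text{in }\Rp,\\
 u=0&\text{on }\partial\Rp,
 \end{cases}
\end{equation}
where $\Rp=\{x=(y,z)\in\R^{n-1}\times\R:z>0\}$ and $n\ge2$. Our main concern is the nonexistence of positive solutions of \eqref{eq:LE} for large $q$. We approach it through the more general problem
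\begin{equation}\label{eq:gen}
 \begin{cases}
 -\Delta_pu=f(u)&\text{in }\Rp,\\
 u=0&\text{on }\partial\Rp.
 \end{cases}
\end{equation}
A solution is a function $u\in C^1(\overline{\Rp})$ which vanishes on the boundary and satisfies the equation weakly; the notation implies no global bound. This is the natural regularity class \cite{DiB,Tol}. We call $u$ \emph{monotone} if $u_z\ge0$, and a \emph{finite strip} is a set $S_L=\R^{n-1}\times(0,L)$.

Let us begin with $p=2$. Gidas and Spruck \cite{GS} excluded positive solutions of \eqref{eq:LE} up to the Sobolev exponent. For bounded solutions the range was enlarged by Dancer \cite{Dan} and by Farina \cite{Far}, and finally Chen, Lin and Zou \cite{CLZ} reached all $q>1$ by showing that a solution would be convex in $z$. Dupaigne, Sirakov and Souplet \cite{DSS} extended this to monotone solutions, and therefore to solutions bounded on finite strips. Very recently, Li and Souplet \cite{LS} found a different proof, based on affine interpolation on finite strips. It covers the Lane-Emden system, as well as nonlinearities with $f(r)/r$ nondecreasing. See also \cite{CHZ} for solutions of the system which are stable outside a compact set.

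For $p=2$ and general $f$, the corresponding question is whether solutions are one-dimensional, that is, depend only on $z$. It goes back to Berestycki, Caffarelli and Nirenberg \cite{BCN}. For $f\ge0$ and bounded solutions, positive answers were given by Farina and Valdinoci \cite{FV} for $n\le5$ and by Dupaigne and Farina \cite{DF} for $n\le11$. For monotone solutions which may be unbounded, Beuvin and Farina \cite{BF} obtained one-dimensionality when $n\le9$, $0\le f\in C^1$ and $\liminf_{r\to\infty}f(r)/r>0$, and when $n=10$ if in addition $f$ grows at most polynomially.

Less is known for $p\ne2$. Zou \cite{Zou} treated Sobolev subcritical exponents. Farina, Montoro, Riey and Sciunzi \cite{FMS12,FMS13,FMRS,FMS17} developed the moving planes method in the half-space and proved the monotonicity of positive solutions with bounded gradient, for positive nonlinearities that include the locally Lipschitz powers. With the stability theory of \cite{DFSV}, this excludes bounded positive solutions of \eqref{eq:LE} for $q<q_c(n-1,p)$. Here $q_c(N,p)$ is the quasilinear Joseph-Lundgren exponent, which is finite as soon as $N>p(p+3)/(p-1)$. In a recent preprint, Galakhov and Salieva \cite{GaS} showed that a bounded gradient forces the solution to be bounded, and they ruled out certain behaviors at infinity for larger $q$. As they point out, the problem for $p\ne2$ and $q\ge q_c(n-1,p)$ remains open.

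There is a similar gap for the parabolic problem
\begin{equation}\label{eq:heat}
 \begin{cases}
 u_t-\Delta u=u^q&\text{in }\Rp\times(-\infty,T),\\
 u=0&\text{on }\partial\Rp\times(-\infty,T),
 \end{cases}
\end{equation}
with $q>1$ and $T\le\infty$. For $T=\infty$, Pol\'a\v cik, Quittner and Souplet \cite{PQS} proved that every bounded positive classical solution is monotone, and that it produces a bounded positive solution in $\R^{n-1}\times\R$. Together with Quittner's optimal theorem in the whole space \cite{Qui}, this gives nonexistence for $q<(n+1)/(n-3)_+$. The reduction cannot go further, because positive steady states exist in $\R^{n-1}$ for the remaining exponents. We know of no general nonexistence result for \eqref{eq:heat} in that range.

In this paper we close both gaps.

\subsection{Main results}
The first theorem is the quasilinear counterpart of the results of \cite{CLZ,DSS}. It holds in the degenerate case $p>2$ as well as in the singular case $p<2$.

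\begin{theorem}\label{thm:LE}
Let $n\ge2$, $p>1$ and $q>p-1$. Let $u\ge0$ be a solution of \eqref{eq:LE} which is either monotone or bounded on each finite strip. Then $u=0$.
\end{theorem}

In particular, \eqref{eq:LE} has no positive solution which is bounded or has bounded gradient. The power structure plays almost no role here. Assume only that
\begin{equation}\label{eq:f}
 f\in C([0,\infty)),\qquad f\ge0,\qquad f\text{ is locally Lipschitz on }(0,\infty),
\end{equation}
and put $F(r)=\int_0^rf$.

\begin{theorem}\label{thm:1D}
Let $n\ge2$, $p>1$, and let $f$ satisfy \eqref{eq:f}. Then every monotone solution $u\ge0$ of \eqref{eq:gen} depends only on $z$. If moreover
\begin{equation}\label{eq:f2}
 F(\infty)=\infty\qquad\text{and}\qquad f(r)>0\ \text{ whenever }F(r)>0,
\end{equation}
then \eqref{eq:gen} has no positive monotone solution.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:1D} is of interest also for $p=2$. It removes the restrictions on $n$ and on the growth of $f$ from the results of \cite{BF} quoted above, and it contains \cite[Theorem~1.2]{LS}. The sign condition on $f$ cannot be dropped: $u=ze^{y_1}$ is a positive monotone solution for $p=2$ and $f(u)=-u$.
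\end{remark}

Our last result concerns classical solutions of \eqref{eq:heat}, that is, solutions which are $C^{2,1}$ in the interior and continuous up to $\partial\Rp$. Again no bound is imposed.

\begin{theorem}\label{thm:heat}
Let $n\ge2$, $q>1$ and $T\le\infty$. Then \eqref{eq:heat} has no positive classical solution with $u_z\ge0$. Consequently, for $T=\infty$ it has no bounded positive classical solution.
\end{theorem}

\subsection{Plan of the proofs}
Our starting point is the following scheme, due to Li and Souplet \cite{LS}. For $p=2$, they compare a monotone solution $u$ on $S_L$ with the affine interpolant $(z/L)U$, where $U(y)=\lim_{z\to\infty}u(y,z)$. A normal average of the positive part of the difference satisfies a linear inequality with a coercive term of size $L^{-2}$. Stability provides polynomial integral bounds, and a cutoff iteration then shows that the positive part vanishes. The conclusion follows as $L\to\infty$.

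When $p\ne2$, the function $zU(y)$ no longer solves a useful equation. We therefore interpolate another quantity. Outside the critical set of $u$, let
\[
 W=|\nabla u|,\qquad \nu=\frac{\nabla u}{W},\qquad \sigma=\nu\cdot e_n,\qquad H=\dv\nu .
\]
For a monotone solution, $0\le\sigma\le1$ and $\sigma=1$ on $\partial\Rp$. It is classical that $\sigma$ is a supersolution of a linear operator $\cL$ with weight $W^p$. The height $z$ is not, but we show that
\begin{equation}\label{eq:key}
 \cL z=2(p-1)\partial_\nu\sigma-2\sigma H-p\sigma W^{1-p}f(u)
\end{equation}
(Lemma~\ref{lem:identities}). The last term has a good sign. The other two involve only derivatives of $\nu$, and they can be absorbed if $\sigma$ is replaced by $G(\sigma)$, with $G$ decreasing and sufficiently convex. If $\ell_L(z)$ is the affine function going from $G(1)$ at $z=0$ to $G(0)$ at $z=L$, we obtain the coercive inequality
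\[
 \cL\log\frac{G(\sigma)}{\ell_L(z)}\ge\frac c{L^2}\quad\text{in }S_L\cap\{W>0\}
\]
(Proposition~\ref{prop:strip}). Since $\int W^p$ grows at most polynomially (Proposition~\ref{prop:growth}), a cutoff iteration yields $G(\sigma)\le\ell_L(z)$. Letting $L\to\infty$ gives $\sigma=1$. The argument uses neither the normal limit nor a strong comparison principle across the critical set, which is why it works for all $p>1$.

The energy bound combines the geometric form of stability \cite{SZ,FSV,FV} with the device, taken from \cite{CFRS,CMS}, of estimating $\dv(W^p\nu)$. We also note that bounding $u_z$ from below by a variable multiple of $|\nabla u|$ is an infinitesimal relative of Caffarelli's sup-convolutions with variable radius \cite{Caf}.

To deduce Theorem~\ref{thm:LE} we need solutions bounded on finite strips to be monotone. The statements in \cite{FMRS,FMS17} assume a globally bounded gradient and do not cover $p-1<q<1$, so we include a proof (Proposition~\ref{prop:mono}). It follows the outline of those papers and of \cite{DP}, except that the weighted Poincar\'e inequality is replaced by a direct test of the equation.

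For Theorem~\ref{thm:heat} we keep the interpolant $(z/L)U$ of \cite{LS}. The coercive term now appears as exponential decay in time. The energy argument is not available, and we control tangential infinity by a barrier built from $u_z$ (Lemma~\ref{lem:barrier}). The latter rests on a comparison between a power of the solution and its derivative, in the spirit of Friedman and McLeod \cite{FM}.

\smallskip

Section~\ref{sec:local} contains the identities and the energy estimates, and Section~\ref{sec:strip} the finite-strip inequality. Theorems~\ref{thm:1D}, \ref{thm:LE} and \ref{thm:heat} are proved in Sections~\ref{sec:1D}, \ref{sec:LE} and \ref{sec:heat}. Two essentially known lemmas are proved in the appendix.

\section{Local estimates and energy growth}\label{sec:local}

We write $d=n-1$. The balls of radius $R$ centered at the origin of $\R^n$ and $\R^d$ are $B_R$ and $B_R^d$, and $B_R^+=B_R\cap\Rp$. We fix cutoffs $\eta_R=\eta_R(y)\in C_c^\infty(B_{2R}^d)$ with $0\le\eta_R\le1$, $\eta_R=1$ on $B_R^d$ and $|\nabla\eta_R|\le C/R$. The letters $c,C$ stand for positive constants whose value may vary.

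\subsection{Standard tools}
We use the following published results.

\begin{itemize}
\item[(T1)] \cite{DiB,Tol} If $-\Delta_pv=h$ in $B_2$ and $|v|,|h|\le M$, then $\|v\|_{C^{1,\alpha}(B_1)}\le C$, where $\alpha>0$ and $C$ depend on $n,p,M$. By odd reflection, the same holds in half-balls if $v=0$ on $\partial\Rp$.

\item[(T2)] \cite{Vaz} If $0\le v\in C^1(\overline{\Rp})$, $v\not\equiv0$, $-\Delta_pv\ge0$ and $v=0$ on $\partial\Rp$, then $v>0$ in $\Rp$ and $v_z>0$ on $\partial\Rp$.

\item[(T3)] \cite{Tru} There is $s=s(n,p)\in(0,1)$ such that $(\fint_Dv^s)^{1/s}\le C(n,p,D)\inf_Dv$ for each domain $D\Subset\Rp$ and each $v\ge0$ with $-\Delta_pv\ge0$ in $\Rp$.

\item[(T4)] \cite{Tru} Let $r\le r_0$ and let $v\ge0$ be bounded and satisfy $-\Delta_pv\le c_0v^{p-1}$ in $B_{2r}$. Then $\sup_{B_r}v\le C_\eps(\fint_{B_{2r}}v^\eps)^{1/\eps}$ for each $\eps>0$ (small exponents follow by the usual interpolation). If also $-\Delta_pv\ge0$, then $\sup_{B_r}v\le C\inf_{B_r}v$. The constants depend on $n,p,c_0,r_0$.

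\item[(T5)] \cite[Theorem~3.1]{KSZ} A nonnegative $p$-harmonic function in $\Rp$ which vanishes continuously on $\partial\Rp$ is a multiple of $z$.
\end{itemize}

The cutoff iteration, which appears in similar forms in \cite{FMS12,LS}, will be used as follows.

\begin{lemma}\label{lem:iter}
Let $\cE:[1,\infty)\to[0,\infty)$ be nondecreasing. If $\cE(R)\le CR^N$ and $\cE(R)\le CR^{-1}\cE(2R)$ for some $C,N$ and all $R\ge1$, then $\cE=0$.
\end{lemma}

\begin{proof}
The second inequality lowers the exponent $N$ in the first by one. After finitely many steps we get $\cE(R)\to0$ as $R\to\infty$, and we conclude by monotonicity.
\end{proof}

\subsection{Identities for the Gauss map}
In this subsection $f$ satisfies \eqref{eq:f} and $u$ is a positive solution of \eqref{eq:gen}, not necessarily monotone. Let $W=|\nabla u|$ and
\[
 \cO=\{x\in\Rp:W(x)>0\}.
\]
In $\cO$ the equation is locally uniformly elliptic and its right-hand side is locally Lipschitz. By (T1) and linear theory \cite{GT}, $u\in C^2(\cO)\cap W^{3,r}_{\loc}(\cO)$ for all $r<\infty$. Let $\nu,\sigma,H$ be as in the introduction, write $\partial_\nu=\nu\cdot\nabla$, and set
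\[
 \sA=I+(p-2)\nu\otimes\nu,\qquad |\xi|_\sA^2=\sA\xi\cdot\xi,\qquad
 K=\sum_{j=1}^n|\nabla\nu_j|_\sA^2,
\]
\[
 \cL h=W^{-p}\dv(W^p\sA\nabla h).
\]
The matrix $\sA$ has eigenvalue $p-1$ on $\R\nu$ and $1$ on $\nu^\perp$. Since $\nu\cdot\partial_\nu\nu=0$, the function $H$ is the trace of $\nabla\nu$ on $\nu^\perp$. Hence, with $a=\min\{1,p-1\}$,
\begin{equation}\label{eq:alg}
 |\xi|_\sA^2\ge a|\xi|^2,\qquad |\xi|_\sA^2\ge(p-1)(\xi\cdot\nu)^2,\qquad H^2\le(n-1)K.
\end{equation}
The derivatives $u_j=\partial_{x_j}u$ satisfy
\begin{equation}\label{eq:lin}
 \dv(W^{p-2}\sA\nabla u_j)=-f'(u)u_j\quad\text{a.e. in }\cO.
\end{equation}
Here $f'(u)$ is defined a.e. in $\cO$, because $u$ has no critical point there.

\begin{lemma}\label{lem:identities}
Almost everywhere in $\cO$ we have \eqref{eq:key} and
\begin{align}
 \cL\sigma&=-K\sigma,\label{eq:Lsigma}\\
 (p-1)\dv(W^p\nu)&=-W^pH-pWf(u),\label{eq:divnu}\\
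 \dv\bigl(W^p(e_n-p\sigma\nu)\bigr)&=p\,\partial_zF(u).\label{eq:stress}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:lin} and the symmetry of $\sA$, the field
\[
 W^{p-2}\sA(u_j\nabla u_n-u_n\nabla u_j)=W^p\sA(\nu_j\nabla\sigma-\sigma\nabla\nu_j)
\]
is divergence free. This means that $\nu_j\cL\sigma=\sigma\cL\nu_j$. Multiply by $\nu_j$, sum over $j$, and use $0=\frac12\cL|\nu|^2=\sum_j\nu_j\cL\nu_j+K$. This gives \eqref{eq:Lsigma}.

Put $\omega=W^{-1}\partial_\nu W$. The equation $\dv(W^{p-1}\nu)=-f(u)$ reads
\begin{equation}\label{eq:omega}
 (p-1)\omega=-H-W^{1-p}f(u).
\end{equation}
Since $\dv(W^p\nu)=W^p(p\omega+H)$, we obtain \eqref{eq:divnu}. Next, the symmetry of $D^2u$ gives
\[
 \partial_zW=\partial_\nu u_z=\partial_\nu(W\sigma)=W(\partial_\nu\sigma+\sigma\omega).
\]
Therefore
\begin{align*}
 W^{-p}\dv(W^pe_n)&=p\,\partial_\nu\sigma+p\sigma\omega,\\
 W^{-p}\dv(W^p\sigma\nu)&=\partial_\nu\sigma+p\sigma\omega+\sigma H.
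\end{align*}
The first line minus $p$ times the second equals $-p\sigma((p-1)\omega+H)$, and \eqref{eq:omega} yields \eqref{eq:stress}. As $\sA e_n=e_n+(p-2)\sigma\nu$, the first line plus $p-2$ times the second gives
\[
 \cL z=2(p-1)\partial_\nu\sigma+p(p-1)\sigma\omega+(p-2)\sigma H.
\]
Inserting \eqref{eq:omega}, we obtain \eqref{eq:key}.
\end{proof}

To integrate these identities we cut off the critical set. Fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$, and put $\zeta_\eps=\zeta(W/\eps)\in C^1(\Rp)$. The next lemma follows from the second-order estimates of Damascelli and Sciunzi \cite{DS}; see the appendix.

\begin{lemma}\label{lem:cutoff}
{\rm(i)} For every compact set $D\subset\Rp$,
\[
 \lim_{\eps\to0}\int_D(W^p+W^{2p-2})|\nabla\zeta_\eps|^2\dd x=0.
\]
{\rm(ii)} Let $X\in C(\overline{\Rp})^n\cap C^1(\cO)^n$ have bounded support. If $|X|\le CW^p$ and $\dv X\in L^1(\cO)$, then
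\[
 \int_\cO\dv X\dd x=-\int_{\R^d}X(y,0)\cdot e_n\dd y.
\]
\end{lemma}

\subsection{Stability and energy estimates}
From now until the end of Section~\ref{sec:1D}, $u$ is a positive monotone solution of \eqref{eq:gen}. By (T2), $\nabla u$ is a positive multiple of $e_n$ at each boundary point. Thus $\sigma$ extends continuously to $\cO\cup\partial\Rp$, with $\sigma=1$ on $\partial\Rp$, and
\begin{equation}\label{eq:away}
 \{x\in\cO\cap B_R:\sigma(x)\le1-\delta\}\Subset\Rp\quad\text{for all }R,\delta>0.
\end{equation}
We first derive a Sternberg-Zumbrun inequality. The test function need not vanish on the boundary.

\begin{proposition}\label{prop:stab}
We have $\sigma>0$ in $\cO$. Moreover, for every $\varphi\in C_c^1(\R^n)$,
\begin{equation}\label{eq:stab}
 \int_\cO W^pK\varphi^2\dd x\le C(p)\int_{\Rp}W^p|\nabla\varphi|^2\dd x.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $u_z(y,z_0)=0$ with $(y,z_0)\in\cO$. By \eqref{eq:lin} and the strong maximum principle, $u_z=0$ in the component of $\cO$ containing this point. Let $I\ni z_0$ be the largest interval with $\{y\}\times I\subset\cO$. On $I$ we have $\partial_z\nabla u(y,\cdot)=0$, so $\nabla u(y,\cdot)$ is a nonzero constant. By continuity of $\nabla u$, this forces $I=(0,\infty)$. Then $u(y,z_0)=u(y,0)=0$, a contradiction.

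For $\delta>0$ let $h(r)=r^{-1}\zeta((1-r)/\delta)$, so that $h'\le-h^2$ on $(0,1]$. Put $\psi=\varphi\zeta_\eps$. By \eqref{eq:away}, $h(\sigma)\psi^2\in C_c^1(\cO)$. Testing \eqref{eq:Lsigma} with this function gives
\begin{align*}
 \int_\cO W^pK\sigma h(\sigma)\psi^2
 &=\int_\cO W^p\bigl(h'(\sigma)|\nabla\sigma|_\sA^2\psi^2+2h(\sigma)\psi\,\sA\nabla\sigma\cdot\nabla\psi\bigr)\\
 &\le\int_{\cO\cap\{\sigma\le1-\delta\}}W^p|\nabla\psi|_\sA^2.
\end{align*}
Let $\eps\to0$, using \eqref{eq:away} and Lemma~\ref{lem:cutoff}(i), and then let $\delta\to0$. This bounds the integral in \eqref{eq:stab} over $\{\sigma<1\}$. On $\{\sigma=1\}$ we have $\nu=e_n$, so $K=0$ a.e. there.
\end{proof}

It is important that the constant in the next lemma does not depend on $f$.

\begin{lemma}\label{lem:energy}
Let $s$ be as in {\rm(T3)}. Let $\eta\in C_c^\infty(\R^n)$ with $0\le\eta\le1$, and put $D=\Rp\cap\supp\eta$. Assume that $\int_Du^s\le M$, and that either $\supp\eta\subset\Rp$ or $\int_DF(u)\le M$. Then
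\[
 \int_{\Rp\cap\{\eta=1\}}\bigl(W^p+|\nabla F(u)|\bigr)\dd x\le C(n,p,\eta,M).
\]
\end{lemma}

\begin{proof}
Set $v=1+u$, $n'=n/(n-1)$ and $\delta=s/(2np)$. Define $\theta>0$ by
\[
 p(1+\delta)=\theta pn'+(1-\theta)s.
\]
The inequality $\delta<s/(np)$ is equivalent to $\theta n'<1$. We may thus fix $m$ with $m-2p-2\ge m\theta n'$. Put
\[
 E=\int_{\Rp}W^p\eta^{m-2},\qquad I=\int_{\Rp}v^{-1-\delta}W^{p+1}\eta^m,\qquad
 J=\int_{\Rp}v^{p(1+\delta)}\eta^{m-2p-2},
\]
and $b=\int_{\partial\Rp}W^p\eta^m\dd y$. All these quantities are finite.

\smallskip
\textbf{Step 1.} \textit{The boundary term.}
If $\supp\eta\subset\Rp$, then $b=0$. Otherwise we apply Lemma~\ref{lem:cutoff}(ii) to $X=\eta^mW^p(e_n-p\sigma\nu)$. By \eqref{eq:stress} and $F(0)=0$,
\[
 (p-1)b=-p\int_{\Rp}F(u)\,\partial_z(\eta^m)+\int_\cO W^p(e_n-p\sigma\nu)\cdot\nabla(\eta^m).
\]
In both cases $b\le C(1+E)$.

\smallskip
\textbf{Step 2.} \textit{Higher integrability of the gradient.}
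By \eqref{eq:alg}, \eqref{eq:stab} with $\varphi=\eta^{m/2}$, and the Cauchy--Schwarz inequality, we have $\int_\cO W^p|H|\eta^m\le CE$. Let $\chi=1+v^{-\delta}\in[1,2]$. We apply Lemma~\ref{lem:cutoff}(ii) to $X=\chi\eta^mW^p\nu$ and use \eqref{eq:divnu} to get
\[
 \delta I+\frac p{p-1}\int_{\Rp}\chi Wf(u)\eta^m
 =2b+\int_\cO\chi W^p\Bigl(\partial_\nu(\eta^m)-\frac{H\eta^m}{p-1}\Bigr).
\]
Since $Wf(u)=|\nabla F(u)|$, it follows that
\begin{equation}\label{eq:IE}
 I+\int_{\Rp}|\nabla F(u)|\eta^m\le C(1+E).
\end{equation}
H\"older's inequality gives $E\le I^{p/(p+1)}J^{1/(p+1)}$. With \eqref{eq:IE} and Young's inequality, we obtain
\begin{equation}\label{eq:EJ}
 E\le C(1+J).
\end{equation}

\smallskip
\textbf{Step 3.} \textit{Interpolation.}
We have $v^p\eta^m+|\nabla(v^p\eta^m)|\le C(W^p+v^p)\eta^{m-1}$. The embedding $W^{1,1}(\Rp)\subset L^{n'}(\Rp)$ and \eqref{eq:EJ} thus give $\|v^p\eta^m\|_{n'}\le C(1+J)$. By the choice of $m$ and H\"older's inequality,
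\[
 J\le\int_D(v^p\eta^m)^{\theta n'}v^{(1-\theta)s}
 \le\|v^p\eta^m\|_{n'}^{\theta n'}\Bigl(\int_Dv^s\Bigr)^{1-\theta}\le C(1+J)^{\theta n'}.
\]
Hence $J\le C$, and we conclude by \eqref{eq:EJ} and \eqref{eq:IE}.
\end{proof}

We now apply this estimate at dyadic scales, first in the interior and then at the boundary.

\begin{proposition}\label{prop:growth}
There exist $C,N>0$, depending on $u$, such that
\[
 \int_{B_R^d\times(0,R)}W^p\dd x\le CR^N,\qquad R\ge1.
\]
\end{proposition}

\begin{proof}
For $R,\rho>0$, the function $\tilde u(x)=\rho^{-1}u(Rx)$ is a positive monotone solution of \eqref{eq:gen} with the nonlinearity $\tilde f(r)=R^p\rho^{1-p}f(\rho r)$. The latter satisfies \eqref{eq:f}, and its primitive obeys
\begin{equation}\label{eq:scaling}
 \tilde F(\tilde u(x))=(R/\rho)^pF(u(Rx)).
\end{equation}
For integers $k\ge0$, put
\[
 Q_k=2^k\bigl(B_2^d\times(2,6)\bigr),\qquad Q_k'=2^k\bigl(B_3^d\times(1,7)\bigr).
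\]
The measure of $Q_k\cap Q_{k+1}$ is a fixed fraction of that of $Q_k$, of $Q_{k+1}$ and of $Q_k'$. Constants below are independent of $k$.

\smallskip
\textbf{Step 1.} \textit{Interior averages.}
Let $\mu_k=\inf_{Q_k'}u$. By (T3) and scaling,
\[
 \mu_{k+1}^s\le\fint_{Q_k\cap Q_{k+1}}u^s\le C\fint_{Q_k'}u^s\le C\mu_k^s.
\]
So there is $\Lambda\ge2$ with $\fint_{Q_k'}u^s\le C\Lambda^{ks}$. We apply Lemma~\ref{lem:energy} to $\tilde u$ with $R=2^k$ and $\rho=\Lambda^k$, taking $\eta\in C_c^\infty(Q_0')$ equal to $1$ on $Q_0$. By \eqref{eq:scaling} and Poincar\'e's inequality on $Q_0$,
\[
 \fint_{Q_k}|F(u)-\beta_k|\le C\Lambda^{kp},\qquad\text{where }\beta_k=\fint_{Q_k}F(u).
\]
Comparing on $Q_k\cap Q_{k+1}$, we get $|\beta_{k+1}-\beta_k|\le C\Lambda^{kp}$. Hence $\beta_k\le C\Lambda^{kp}$.

\smallskip
\textbf{Step 2.} \textit{The estimate up to the boundary.}
Let $P_k=Q_k-2^{k+1}e_n=2^k(B_2^d\times(0,4))$. Since $u$ and $F(u)$ are nondecreasing in $z$,
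\[
 \fint_{P_k}u^s\le C\Lambda^{ks},\qquad\fint_{P_k}F(u)\le C\Lambda^{kp}.
\]
Now take $R=2^k$, $\rho=(2\Lambda)^k$, and $\eta\in C_c^\infty(B_2^d\times(-4,4))$ equal to $1$ on $B_1^d\times(0,1)$. By \eqref{eq:scaling}, Lemma~\ref{lem:energy} applies to $\tilde u$ with $M$ independent of $k$. It shows that the mean of $W^p$ over $B_{2^k}^d\times(0,2^k)$ is at most $C\Lambda^{kp}$, which proves the proposition.
\end{proof}

\section{The finite-strip reduction}\label{sec:strip}

Recall that $a=\min\{1,p-1\}$. We set
\[
 \kappa=\frac{n+p-2}a\ge1,\qquad g(r)=\kappa(1-r)(3-r),\qquad G=e^g.
\]
On $[0,1]$ we have $g'\le-2\kappa$, $g''=2\kappa$ and $0\le g\le3\kappa$. For $L>0$, the affine interpolant between $G(1)=1$ and $G(0)=e^{3\kappa}$ is
\[
 \ell_L(z)=1+(e^{3\kappa}-1)\frac zL,\qquad 0\le z\le L.
\]
We measure the excess of $G(\sigma)$ over this interpolant by
\[
 w_L=g(\sigma)-\log\ell_L(z).
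\]
This function is continuous on $\overline{S_L}\cap\{W>0\}$, and it satisfies
\begin{equation}\label{eq:wbdry}
 w_L\le3\kappa,\qquad w_L=0\ \text{ for }z=0,\qquad w_L\le0\ \text{ for }z=L.
\end{equation}
The following inequality is the core of the proof of Theorem~\ref{thm:1D}.

\begin{proposition}\label{prop:strip}
For every $L>0$,
\[
 \cL w_L\ge\frac a{8L^2}\quad\text{a.e. in }\cO\cap S_L.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:Lsigma} and \eqref{eq:alg},
\[
 \cL g(\sigma)=g''(\sigma)|\nabla\sigma|_\sA^2-g'(\sigma)K\sigma
 \ge2\kappa(p-1)(\partial_\nu\sigma)^2+\frac{2\kappa}{n-1}\sigma H^2.
\]
Let $\tau=\ell_L'/\ell_L$. Then $\tau'=-\tau^2$, and $\tau\ge(1-e^{-3\kappa})/L\ge1/(2L)$ on $[0,L]$. Using \eqref{eq:key} and $\sigma f(u)\ge0$, we find
\[
 -\cL\log\ell_L=\tau^2|e_n|_\sA^2-\tau\cL z\ge a\tau^2-2(p-1)\tau\,\partial_\nu\sigma+2\tau\sigma H.
\]
We add the two inequalities and complete the squares. Since $0<\sigma\le1$,
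\begin{align*}
 \cL w_L&\ge a\tau^2+(p-1)\bigl(2\kappa(\partial_\nu\sigma)^2-2\tau\,\partial_\nu\sigma\bigr)
 +\sigma\Bigl(\frac{2\kappa}{n-1}H^2+2\tau H\Bigr)\\
 &\ge\Bigl(a-\frac{p-1}{2\kappa}-\frac{n-1}{2\kappa}\Bigr)\tau^2=\frac a2\tau^2\ge\frac a{8L^2}.\qedhere
\end{align*}
\end{proof}

\section{Proof of Theorem~\ref{thm:1D}}\label{sec:1D}

\subsection{Vanishing of the positive part}
The coercive term of Proposition~\ref{prop:strip} is small, but it is enough to overcome polynomial growth of the weight.

\begin{proposition}\label{prop:vanish}
For every $L>0$, we have $G(\sigma)\le\ell_L(z)$ in $\cO\cap S_L$.
\end{proposition}

\begin{proof}
Fix $\delta>0$. Let $h=(w_L-\delta)_+$ in $\cO\cap S_L$ and $h=0$ elsewhere. Since $h\le3\kappa$, Proposition~\ref{prop:strip} gives
\[
 \cL w_L\ge\lambda_Lh\quad\text{a.e. in }\cO\cap S_L,\qquad\lambda_L=\frac a{24\kappa L^2}.
\]
Put $\psi=\eta_R\zeta_\eps$. By \eqref{eq:wbdry}, the function $h\psi^2$ is Lipschitz with compact support in $\cO\cap S_L$. Testing with it, we obtain
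\[
 \lambda_L\int_\cO W^ph^2\psi^2
 \le-\int_\cO W^p\bigl(|\nabla h|_\sA^2\psi^2+2h\psi\,\sA\nabla h\cdot\nabla\psi\bigr)
 \le\int_\cO W^ph^2|\nabla\psi|_\sA^2.
\]
Where $h>0$ we have $g(\sigma)>\delta$, hence $\sigma\le1-\delta/(3\kappa)$. By \eqref{eq:away} and Lemma~\ref{lem:cutoff}(i), the contribution of $\nabla\zeta_\eps$ therefore tends to zero with $\eps$. Thus
\[
 \cE(R):=\int_{B_R^d\times(0,L)}W^ph^2\dd x\le\frac C{\lambda_LR^2}\,\cE(2R),\qquad R\ge1.
\]
By Proposition~\ref{prop:growth}, $\cE$ grows at most polynomially. Lemma~\ref{lem:iter} gives $\cE=0$, so that $w_L\le\delta$ in $\cO\cap S_L$. It remains to let $\delta\to0$.
\end{proof}

\subsection{Completion of proof of Theorem~\ref{thm:1D}}
We may assume $u\not\equiv0$, so $u>0$ by (T2). Fix $x\in\cO$ and let $L\to\infty$ in Proposition~\ref{prop:vanish}. We get $G(\sigma(x))\le1$, that is, $\sigma(x)=1$. Hence $\nabla_yu=0$ in $\cO$. This also holds outside $\cO$, where $\nabla u=0$. Therefore $u=u(z)$.

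The function $(u')^{p-1}$ is then $C^1$, with derivative $-f(u)\le0$. It follows that $\int_0^\infty f(u)\dd z<\infty$ and that
\[
 \tfrac{p-1}p(u')^p+F(u)=\tfrac{p-1}pu'(0)^p>0.
\]
If $F(\infty)=\infty$, then $u$ increases to a finite limit $\rho$ and $u'$ decreases to $0$. Consequently $F(\rho)>0$ and $f(\rho)=0$, which is incompatible with \eqref{eq:f2}.
\qed

\section{Proof of Theorem~\ref{thm:LE}}\label{sec:LE}

What remains to be shown is the following monotonicity property.

\begin{proposition}\label{prop:mono}
Let $p>1$ and let $f$ satisfy \eqref{eq:f}. Assume that $f>0$ on $(0,\infty)$ and that $f(r)=o(r^{p-1})$ as $r\to0$. Then every positive solution $u$ of \eqref{eq:gen} which is bounded on finite strips is monotone.
\end{proposition}

We fix such a solution $u$. Let $\cF$ be the family of all positive solutions $v$ of \eqref{eq:gen} such that $\sup_{S_L}v\le\sup_{S_L}u$ for every $L>0$. It is invariant under translations in $y$. By (T1), the gradients of its members are bounded on finite strips. We write $v^\lambda(y,z)=v(y,2\lambda-z)$.

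\subsection{Compactness of the translates}
We need a Carleson estimate, which is proved in the appendix.

\begin{lemma}\label{lem:carleson}
Let $R\ge1$, and let $0\le v\in C^1(\overline{\Rp})$ vanish on $\partial\Rp$ and satisfy $0\le-\Delta_pv\le c_0v^{p-1}$ in $B_{8R}^+$. Then $\sup_{B_R^+}v\le C(n,p,R,c_0)\,v(e_n)$.
\end{lemma}

As in \cite{FMS17}, it shows that reflection can fail only where the solution is not small.

\begin{lemma}\label{lem:compact}
{\rm(i)} Every sequence in $\cF$ has a subsequence $(v_k)$ such that, in $C^1_{\loc}(\overline{\Rp})$, either $v_k\to v\in\cF$, or else $v_k\to0$ and $v_k/v_k(e_n)\to z$.

{\rm(ii)} For each $L>0$ there is $\gamma>0$ with the following property. If $v\in\cF$, $0<\lambda\le L$, $x\in S_\lambda$ and $v(x)\ge v^\lambda(x)$, then $\lambda\ge\gamma$ and $v^\lambda(x)\ge\gamma$.
\end{lemma}

\begin{proof}
(i) The functions $\hat v_k=v_k/v_k(e_n)$ solve $-\Delta_p\hat v_k=c_k\hat v_k^{p-1}$, where $c_k=f(v_k)/v_k^{p-1}$ is bounded on finite strips, uniformly in $k$. By Lemma~\ref{lem:carleson} and (T1), we may assume that $\hat v_k\to\hat v$ in $C^1_{\loc}(\overline{\Rp})$, with $\hat v(e_n)=1$, and that $v_k(e_n)\to\mu\ge0$. If $\mu>0$, then $v_k\to\mu\hat v$, which belongs to $\cF$ by (T2). If $\mu=0$, then $v_k\to0$ and $c_k\to0$ locally uniformly. In this case $\hat v$ is $p$-harmonic, and $\hat v=z$ by (T5).

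(ii) Otherwise, after translations, there are $v_k\in\cF$ and $0<z_k<\lambda_k\le L$ such that
\[
 v_k(0,z_k)\ge v_k(0,2\lambda_k-z_k),\qquad \min\{\lambda_k,v_k(0,2\lambda_k-z_k)\}\to0.
\]
By the mean value theorem, $\partial_zv_k(0,z_k')\le0$ for some $z_k'\in(0,2\lambda_k)$. This rules out the second alternative in (i). So, along a subsequence, $v_k\to v\in\cF$ and $\lambda_k\to\lambda$. Since $v_z(0,0)>0$, we have $\lambda>0$. Then $\liminf v_k(0,2\lambda_k-z_k)\ge\min_{[\lambda,2\lambda]}v(0,\cdot)>0$, a contradiction.
\end{proof}

\subsection{Moving planes}
We first exclude regions of local symmetry, in the sense of \cite{DP}.

\begin{lemma}\label{lem:nosym}
Let $v\in\cF$ and $\lambda>0$ satisfy $v\le v^\lambda$ in $S_\lambda$. Then the set
\[
 \cZ=\{x\in S_{2\lambda}:\ v(x)=v^\lambda(x),\ \nabla v(x)=\nabla v^\lambda(x)\ne0\}
\]
is empty.
\end{lemma}

\begin{proof}
In this proof $W$, $\cO$ and $\zeta_\eps$ refer to $v$. The set $\cZ$ is symmetric about $\{z=\lambda\}$ and relatively closed in $\cO\cap S_{2\lambda}$. Near a point $x_0\in\cZ$, both $v$ and $v^\lambda$ are $C^2$. Their difference solves a linear uniformly elliptic equation with bounded coefficients. It is odd about $\{z=\lambda\}$, and $v^\lambda-v\ge0$ below this plane. Hence it vanishes near $x_0$: this follows from Hopf's lemma if $x_0$ lies on the plane, and from the strong maximum principle otherwise. So $\cZ$ is open.

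By Lemma~\ref{lem:compact}(ii), symmetry and continuity, $v=v^\lambda\ge\gamma$ on $\cZ$. Thus $f(v)\ge c>0$ on $\cZ$, and $\overline\cZ$ does not meet $\partial S_{2\lambda}$. It follows that $\ind_\cZ\zeta_\eps\eta_R\in C_c^1(\Rp)$. Testing the equation with this function gives
\[
 c\int_\cZ\zeta_\eps\eta_R\le\int_\cZ W^{p-1}|\nabla\eta_R|+\int_\cZ\eta_RW^{p-1}|\nabla\zeta_\eps|.
\]
The last term tends to zero as $\eps\to0$, by Lemma~\ref{lem:cutoff}(i). Since $W$ is bounded in $S_{2\lambda}$, the function $\cE(R)=|\cZ\cap\{|y|<R\}|$ satisfies $\cE(R)\le CR^{-1}\cE(2R)$. By Lemma~\ref{lem:iter}, the open set $\cZ$ has measure zero, so it is empty.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mono}]
Put $\Omega_\lambda=\{x\in S_\lambda:u(x)>u^\lambda(x)\}$. It suffices to show that $\Omega_\lambda=\emptyset$ for all $\lambda>0$. Suppose not, and let $\lambda_*=\inf\{\lambda>0:\Omega_\lambda\ne\emptyset\}$. Lemma~\ref{lem:compact}(ii) gives $\lambda_*>0$, and $\Omega_{\lambda_*}=\emptyset$ by continuity. Choose $\lambda_k\in(\lambda_*,\lambda_*+1)$ with $\lambda_k\to\lambda_*$ and $\Omega_{\lambda_k}\ne\emptyset$. By Lemma~\ref{lem:compact}(ii) again,
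\begin{equation}\label{eq:range}
 \gamma\le u^{\lambda_k}<u\le C\quad\text{in }\Omega_{\lambda_k}.
\end{equation}
Here and below, constants are independent of $k$ and $R$.

\smallskip
\textbf{Step 1.} \textit{The gradient is small on $\Omega_{\lambda_k}$.}
We claim that $\eps_k:=\sup_{\Omega_{\lambda_k}}|\nabla u|\to0$. If not, along a subsequence there are points $(y_k,z_k)\in\Omega_{\lambda_k}$ at which $|\nabla u|\ge c$. By \eqref{eq:range} and Lemma~\ref{lem:compact}(i), we may assume that $u(\cdot+y_k,\cdot)\to v\in\cF$ and $z_k\to z_0\in(0,\lambda_*]$. Put $x_0=(0,z_0)$. Then
\[
 v\le v^{\lambda_*}\ \text{ in }S_{\lambda_*},\qquad v(x_0)=v^{\lambda_*}(x_0),\qquad\nabla v(x_0)\ne0.
\]
If $z_0<\lambda_*$, then $x_0$ is an interior minimum point of $v^{\lambda_*}-v$. If $z_0=\lambda_*$, then the mean value theorem gives $v_z(x_0)\le0$, while $v\le v^{\lambda_*}$ gives $v_z(x_0)\ge0$. In both cases $\nabla v(x_0)=\nabla v^{\lambda_*}(x_0)$, contrary to Lemma~\ref{lem:nosym}.

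\smallskip
\textbf{Step 2.} \textit{Weak comparison.}
Write $\lambda=\lambda_k$ and $h=(u-u^\lambda)_+$ in $S_\lambda$. This function is bounded, Lipschitz, and zero on $\partial S_\lambda$. On $\Omega_\lambda$ put $\rho=|\nabla u|+|\nabla u^\lambda|\le C$ and
\[
 \Theta=\bigl(|\nabla u|^{p-2}\nabla u-|\nabla u^\lambda|^{p-2}\nabla u^\lambda\bigr)\cdot\nabla h\ge0.
\]
Where $\rho>0$ we have the standard inequality $\Theta\ge c\rho^{p-2}|\nabla h|^2$. Therefore
\begin{equation}\label{eq:Theta}
 |\nabla u|^{2p-2}|\nabla h|^2\le\eps_k^{p-1}\rho^{p-1}|\nabla h|^2\le C\eps_k^{p-1}\Theta\quad\text{in }\Omega_\lambda.
\end{equation}
For $R\ge1$, set
\[
 I=\int_{\Omega_\lambda}(h\eta_R)^n,\qquad J=\int_{\Omega_\lambda}\Theta h^{n-2}\eta_R^n,\qquad
 Y=\int_{\Omega_\lambda}(h\eta_R)^{n-1}.
\]
We test the difference of the equations for $u$ and $u^\lambda$ with $h^{n-1}\eta_R^n$. Since $f$ is Lipschitz on the range in \eqref{eq:range} and the gradients are bounded, we get
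\[
 J\le CI+CR^{-1}Y.
\]
Next we test the equation for $u$ alone with $(h\eta_R)^n$. Since $f(u)\ge c$ in $\Omega_\lambda$, \eqref{eq:Theta} and the Cauchy--Schwarz inequality give
\[
 cI\le n\int_{\Omega_\lambda}|\nabla u|^{p-1}|\nabla h|\,h^{n-1}\eta_R^n+CR^{-1}Y
 \le C\bigl(\eps_k^{p-1}IJ\bigr)^{1/2}+CR^{-1}Y.
\]
Hence $I\le C\eps_k^{p-1}J+CR^{-1}Y$. For $k$ large, the two estimates and H\"older's inequality yield
\[
 I\le CR^{-1}Y\le CR^{-1}I^{(n-1)/n}R^{(n-1)/n},
\]
that is, $I\le C/R$. Letting $R\to\infty$, we find $\Omega_{\lambda_k}=\emptyset$, a contradiction.
\end{proof}

\subsection{Completion of proof of Theorem~\ref{thm:LE}}
For $q>p-1$, the function $f(r)=r^q$ satisfies \eqref{eq:f}, \eqref{eq:f2} and the hypotheses of Proposition~\ref{prop:mono}. If $u\not\equiv0$, then $u>0$ by (T2). Moreover $u$ is monotone, either by assumption or by Proposition~\ref{prop:mono}. This contradicts Theorem~\ref{thm:1D}.
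\qed

\section{Proof of Theorem~\ref{thm:heat}}\label{sec:heat}

Suppose that $u$ is a positive classical solution of \eqref{eq:heat} with $u_z\ge0$. We extend it as an odd function of $z$. By parabolic regularity, the extension and its derivative $\xi=u_z\ge0$ are $C^{2,1}$ in $\R^n\times(-\infty,T)$, and
\[
 u_t-\Delta u=|u|^{q-1}u,\qquad \xi_t-\Delta\xi=q|u|^{q-1}\xi.
\]
As $\xi(\cdot,t)\not\equiv0$ for each $t$, the strong maximum principle gives $\xi>0$. We set
\[
 \cP=\partial_t-\Delta-|u|^{q-1},
\]
so that $\cP u=0$.

\subsection{The normal limit and a barrier at infinity}
The limit $U(y,t)=\lim_{z\to\infty}u(y,z,t)$ takes values in $(0,\infty]$ and is lower semicontinuous.

\begin{lemma}\label{lem:U}
For each $t<T$, the function $U(\cdot,t)$ is finite a.e. in $\R^d$.
\end{lemma}

\begin{proof}
We use Kaplan's eigenfunction method; see \cite{QS}. Let $\varphi_1>0$ be the first Dirichlet eigenfunction of $B_1$, with eigenvalue $\lambda_1$ and $\int\varphi_1=1$. For $X=(y,z)$ with $z>1$, the function $m(t)=\int_{B_1}u(X+x,t)\varphi_1(x)\dd x$ satisfies $m'\ge m^q-\lambda_1m$. Since $m$ does not blow up before $T$, the value $m(t)$ is bounded independently of $X$. Letting $z\to\infty$, we obtain $U(\cdot,t)\in L^1_{\loc}(\R^d)$ by monotone convergence.
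\end{proof}

The next lemma makes up for the absence of a growth assumption.

\begin{lemma}\label{lem:barrier}
Let $t_0<t_1<T$. There is a positive function $\Xi\in C^{2,1}(\R^n\times[t_0,t_1])$ such that $\cP\Xi>0$ for $z>0$, and $u/\Xi\to0$ as $|x|\to\infty$, uniformly in $t\in[t_0,t_1]$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \textit{A Gaussian lower bound.}
Let $\eps>0$. Since $\xi$ is a positive supersolution of the heat equation, it dominates the heat flow started at time $t_0-1-1/\eps$ from a small nonnegative bump supported in $B_1$. Hence
\begin{equation}\label{eq:gauss}
 \xi(x,t)\ge c_\eps e^{-\eps|x|^2}\quad\text{in }\R^n\times[t_0-1,t_1].
\end{equation}

\smallskip
\textbf{Step 2.} \textit{An inequality with absorption.}
Let $m=2q/(q-1)>2$, $\alpha=(q-1)/m$ and $Z=|u|^m\xi^{1-m}$. The function $(r_1,r_2)\mapsto|r_1|^mr_2^{1-m}$ is $C^2$ and convex on $\R\times(0,\infty)$. Therefore
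\[
 Z_t-\Delta Z\le\bigl(m-(m-1)q\bigr)|u|^{q-1}Z=-q\,\xi^{\alpha(m-1)}Z^{1+\alpha}.
\]
Fix $(\bar x,\bar t)\in\R^n\times[t_0,t_1]$, and let $\mu$ be the infimum of $\xi$ over the cylinder $\{|x-\bar x|<1\}\times(\bar t-1,\bar t\,]$. There $Y=\mu^{m-1}Z$ satisfies $Y_t-\Delta Y+Y^{1+\alpha}\le0$. We compare $Y$ with the Keller-Osserman supersolution
\[
 C(n,\alpha)\bigl(1-|x-\bar x|^2\bigr)^{-2/\alpha}+\bigl(\alpha(t-\bar t+1)\bigr)^{-1/\alpha},
\]
which is infinite on the parabolic boundary, and obtain $Z(\bar x,\bar t)\le C\mu^{1-m}$. As $\eps$ is arbitrary in \eqref{eq:gauss}, it follows that
\begin{equation}\label{eq:Z}
 Z\le C_\eps e^{\eps|x|^2}\quad\text{in }\R^n\times[t_0,t_1],\ \text{ for every }\eps>0.
\end{equation}

\smallskip
\textbf{Step 3.} \textit{The barrier.}
With $t_2=t_1+1$, set
\[
 \Gamma=(t_2-t)^{-n/2}\exp\frac{|x|^2}{4(t_2-t)},\qquad\Xi=\xi^{1-1/m}\Gamma^{1/m}.
\]
We have $\Gamma_t=\Delta\Gamma$. Since weighted geometric means are concave,
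\[
 \Xi_t-\Delta\Xi\ge\Bigl(1-\frac1m\Bigr)q|u|^{q-1}\Xi=\frac{q+1}2|u|^{q-1}\Xi.
\]
So $\cP\Xi>0$ for $z>0$. Finally, $|u|/\Xi=(Z/\Gamma)^{1/m}\to0$ as $|x|\to\infty$, by \eqref{eq:Z}.
\end{proof}

\subsection{Completion of proof of Theorem~\ref{thm:heat}}
Fix $L>0$ and $t_0<t_1<T$. We add to the affine function $z/L$ a term which decays in time:
\[
 \theta(z,t)=\frac zL+2e^{-(t-t_0)/L^2}\cos\frac zL,\qquad0\le z\le L.
\]
Then $\theta>0$ and $\theta_t=\theta_{zz}$. Moreover $\theta\ge1$ when $z=L$ or $t=t_0$, because $\cos1>1/2$. We claim that
\begin{equation}\label{eq:claim}
 u\le\theta U\quad\text{in }\overline{S_L}\times[t_0,t_1].
\end{equation}

Suppose not. The function $(u-\theta U)/\Xi$ is upper semicontinuous and bounded above by $u/\Xi$. By Lemma~\ref{lem:barrier}, it attains a positive maximum $M$ at some point $(\bar x,\bar t)$. Since $u\le U$, we have $0<\bar z<L$ and $\bar t>t_0$. The $C^{2,1}$ function
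\[
 \phi=\frac{u-M\Xi}\theta
\]
satisfies $\phi\le U$, with equality at $(\bar x,\bar t)$. As $U$ does not depend on $z$, we get $\phi_z(\bar x,\bar t)=0$.

The translates $u_k(x,t)=u(x+ke_n,t)$ increase to $U$. Let $\tilde\phi=\phi-|x-\bar x|^4-(t-\bar t)^2$, and let $(x_k,t_k')$ be a minimum point of $u_k-\tilde\phi$ on a small cylinder $\{|x-\bar x|\le r\}\times[\bar t-r,\bar t\,]$. The minimum values $\delta_k$ are nonpositive and nondecreasing. At any cluster point of $(x_k,t_k')$ we have $u_j-\tilde\phi\le\lim\delta_k$ for all $j$, hence $U-\tilde\phi\le\lim\delta_k\le0$. It follows that $(x_k,t_k')\to(\bar x,\bar t)$ and $\delta_k\to0$. For large $k$, minimality gives
\[
 \tilde\phi_t-\Delta\tilde\phi\ge\partial_tu_k-\Delta u_k=u_k^q=(\tilde\phi+\delta_k)^q\quad\text{at }(x_k,t_k').
\]
In the limit, $\phi_t-\Delta\phi\ge U^q\ge u^{q-1}\phi$ at $(\bar x,\bar t)$. At this point, therefore,
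\[
 -M\cP\Xi=\cP(\theta\phi)=\theta\cP\phi+(\theta_t-\theta_{zz})\phi-2\theta_z\phi_z\ge0.
\]
This contradicts $\cP\Xi>0$ and proves \eqref{eq:claim}.

Letting $t_0\to-\infty$ in \eqref{eq:claim}, we obtain
\[
 u(y,z,t_1)\le\frac zLU(y,t_1),\qquad0<z<L.
\]
By Lemma~\ref{lem:U} we may choose $y$ with $U(y,t_1)<\infty$. Letting $L\to\infty$ then contradicts $u>0$. This proves the first assertion. The second follows from it, because bounded positive solutions with $T=\infty$ satisfy $u_z>0$ by \cite{PQS}; see also \cite[Section~21]{QS}.
\qed

\appendix
\section{Proof of Lemmas~\ref{lem:cutoff} and \ref{lem:carleson}}

\begin{proof}[Proof of Lemma~\ref{lem:cutoff}]
(i) We follow \cite{DS}. Let $\beta=(2-p)_+\in[0,1)$ and $\Sigma=\sum_j|\nabla u_j|_\sA^2$. Since $\nabla W=\sum_j\nu_j\nabla u_j$, we have $|\nabla W|_\sA^2\le\Sigma$. Take $\varphi\in C_c^\infty(\Rp)$ with $\varphi=1$ on $D$. We test \eqref{eq:lin} with $u_jW^{-\beta}\zeta_\eps\varphi^2$ and sum over $j$. The term containing $\nabla\zeta_\eps$ is nonnegative, because $\zeta'\ge0$. Dropping it, we get
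\[
 (1-\beta)\int_\cO W^{p-2-\beta}\Sigma\,\zeta_\eps\varphi^2
 \le\int_\cO|f'(u)|W^{2-\beta}\varphi^2+2\int_\cO W^{p-1-\beta}\Sigma^{1/2}\zeta_\eps|\varphi|\,|\nabla\varphi|_\sA.
\]
On $\supp\varphi$, the functions $f'(u)$, $W^{2-\beta}$ and $W^{p-\beta}$ are bounded. By Young's inequality and monotone convergence, $W^{p-2-\beta}\Sigma\in L^1(D\cap\cO)$. Since $\min\{p,2p-2\}=p-\beta$, we have on $D$
\[
 (W^p+W^{2p-2})|\nabla\zeta_\eps|^2\le CW^{p-2-\beta}\Sigma\,\ind_{\{\eps<W<2\eps\}},
\]
and (i) follows by dominated convergence.

(ii) Apply the divergence theorem to the $C^1$ field $\zeta_\eps X$ in $\{z>\delta\}$. By (i) and the Cauchy--Schwarz inequality, the integral of $X\cdot\nabla\zeta_\eps$ over this set tends to zero as $\eps\to0$. Then let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:carleson}]
A point $(y,z)\in B_{2R}^+$ can be joined to $e_n$ by a chain of at most $C(1+|\log z|)$ overlapping balls whose doubles lie in $B_{8R}^+$. The Harnack inequality in (T4) gives $v(y,z)\le Cz^{-N}v(e_n)$ for some $N>0$. Hence $\int_{B_{2R}^+}v^\eps\le Cv(e_n)^\eps$ with $\eps=1/(2N)$. The extension of $v$ by zero satisfies $-\Delta_pv\le c_0v^{p-1}$ in $B_{2R}$. Indeed, one may test the inequality with $\min\{v/\delta,1\}\varphi$, where $0\le\varphi\in C_c^\infty(B_{2R})$, and let $\delta\to0$. The local bound in (T4) concludes the proof.
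\end{proof}

\begin{thebibliography}{99}

\bibitem{BCN} H.~Berestycki, L.~Caffarelli and L.~Nirenberg, \emph{Further qualitative properties for elliptic equations in unbounded domains}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{25} (1997), 69--94.

\bibitem{BF} N.~Beuvin and A.~Farina, \emph{One-dimensional symmetry results for semilinear equations and inequalities on half-spaces}, arXiv:2509.08431.

\bibitem{CFRS} X.~Cabr\'e, A.~Figalli, X.~Ros-Oton and J.~Serra, \emph{Stable solutions to semilinear elliptic equations are smooth up to dimension 9}, Acta Math. \textbf{224} (2020), 187--252.

\bibitem{CMS} X.~Cabr\'e, P.~Miraglio and M.~Sanch\'on, \emph{Optimal regularity of stable solutions to nonlinear equations involving the $p$-Laplacian}, Adv. Calc. Var. \textbf{15} (2022), 749--785.

\bibitem{Caf} L.~Caffarelli, \emph{A Harnack inequality approach to the regularity of free boundaries. Part I}, Rev. Mat. Iberoamericana \textbf{3} (1987), 139--162.

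\bibitem{CLZ} Z.~Chen, C.-S.~Lin and W.~Zou, \emph{Monotonicity and nonexistence results to cooperative systems in the half space}, J. Funct. Anal. \textbf{266} (2014), 1088--1105.

\bibitem{CHZ} Z.~Cheng, L.-H.~Huang and W.~Zou, \emph{Nonexistence of positive solutions stable outside a compact set for the Lane--Emden system in a half-space}, arXiv:2611.10421.

\bibitem{DFSV} L.~Damascelli, A.~Farina, B.~Sciunzi and E.~Valdinoci, \emph{Liouville results for $m$-Laplace equations of Lane--Emden--Fowler type}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 1099--1119.

\bibitem{DP} L.~Damascelli and F.~Pacella, \emph{Monotonicity and symmetry of solutions of $p$-Laplace equations, $1<p<2$, via the moving plane method}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{26} (1998), 689--707.

\bibitem{DS} L.~Damascelli and B.~Sciunzi, \emph{Regularity, monotonicity and symmetry of positive solutions of $m$-Laplace equations}, J. Differential Equations \textbf{206} (2004), 483--515.

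\bibitem{Dan} E.~N.~Dancer, \emph{Some notes on the method of moving planes}, Bull. Austral. Math. Soc. \textbf{46} (1992), 425--434.

\bibitem{DiB} E.~DiBenedetto, \emph{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}, Nonlinear Anal. \textbf{7} (1983), 827--850.

\bibitem{DF} L.~Dupaigne and A.~Farina, \emph{Classification and Liouville-type theorems for semilinear elliptic equations in unbounded domains}, Anal. PDE \textbf{15} (2022), 551--566.

\bibitem{DSS} L.~Dupaigne, B.~Sirakov and Ph.~Souplet, \emph{A Liouville-type theorem for the Lane-Emden equation in a half-space}, Int. Math. Res. Not. (2022), 9024--9043.

\bibitem{Far} A.~Farina, \emph{On the classification of solutions of the Lane-Emden equation on unbounded domains of $\R^N$}, J. Math. Pures Appl. \textbf{87} (2007), 537--561.

\bibitem{FMRS} A.~Farina, L.~Montoro, G.~Riey and B.~Sciunzi, \emph{Monotonicity of solutions to quasilinear problems with a first-order term in half-spaces}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{32} (2015), 1--22.

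\bibitem{FMS12} A.~Farina, L.~Montoro and B.~Sciunzi, \emph{Monotonicity and one-dimensional symmetry for solutions of $-\Delta_pu=f(u)$ in half-spaces}, Calc. Var. Partial Differential Equations \textbf{43} (2012), 123--145.

\bibitem{FMS13} A.~Farina, L.~Montoro and B.~Sciunzi, \emph{Monotonicity of solutions of quasilinear degenerate elliptic equations in half-spaces}, Math. Ann. \textbf{357} (2013), 855--893.

\bibitem{FMS17} A.~Farina, L.~Montoro and B.~Sciunzi, \emph{Monotonicity in half-spaces of positive solutions to $-\Delta_pu=f(u)$ in the case $p>2$}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{17} (2017), 1207--1229.

\bibitem{FSV} A.~Farina, B.~Sciunzi and E.~Valdinoci, \emph{Bernstein and De Giorgi type problems: new results via a geometric approach}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{7} (2008), 741--791.

\bibitem{FV} A.~Farina and E.~Valdinoci, \emph{Flattening results for elliptic PDEs in unbounded domains with applications to overdetermined problems}, Arch. Ration. Mech. Anal. \textbf{195} (2010), 1025--1058.

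\bibitem{FM} A.~Friedman and B.~McLeod, \emph{Blow-up of positive solutions of semilinear heat equations}, Indiana Univ. Math. J. \textbf{34} (1985), 425--447.

\bibitem{GaS} E.~Galakhov and O.~Salieva, \emph{Apriori estimates and nonexistence results for some quasilinear problems in a half-space}, arXiv:2608.29155.

\bibitem{GS} B.~Gidas and J.~Spruck, \emph{A priori bounds for positive solutions of nonlinear elliptic equations}, Comm. Partial Differential Equations \textbf{6} (1981), 883--901.

\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{KSZ} T.~Kilpel\"ainen, H.~Shahgholian and X.~Zhong, \emph{Growth estimates through scaling for quasilinear partial differential equations}, Ann. Acad. Sci. Fenn. Math. \textbf{32} (2007), 595--599.

\bibitem{LS} Y.~Li and Ph.~Souplet, \emph{Liouville theorem for monotone solutions of the Lane-Emden system in a half-space}, arXiv:2611.02113.

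\bibitem{PQS} P.~Pol\'a\v cik, P.~Quittner and Ph.~Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part II: Parabolic equations}, Indiana Univ. Math. J. \textbf{56} (2007), 879--908.

\bibitem{Qui} P.~Quittner, \emph{Optimal Liouville theorems for superlinear parabolic problems}, Duke Math. J. \textbf{170} (2021), 1113--1136.

\bibitem{QS} P.~Quittner and Ph.~Souplet, \emph{Superlinear Parabolic Problems}, 2nd ed., Birkh\"auser, 2019.

\bibitem{SZ} P.~Sternberg and K.~Zumbrun, \emph{A Poincar\'e inequality with applications to volume-constrained area-minimizing surfaces}, J. Reine Angew. Math. \textbf{503} (1998), 63--85.

\bibitem{Tol} P.~Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations \textbf{51} (1984), 126--150.

\bibitem{Tru} N.~S.~Trudinger, \emph{On Harnack type inequalities and their application to quasilinear elliptic equations}, Comm. Pure Appl. Math. \textbf{20} (1967), 721--747.

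\bibitem{Vaz} J.~L.~V\'azquez, \emph{A strong maximum principle for some quasilinear elliptic equations}, Appl. Math. Optim. \textbf{12} (1984), 191--202.

\bibitem{Zou} H.~Zou, \emph{A priori estimates and existence for quasi-linear elliptic equations}, Calc. Var. Partial Differential Equations \textbf{33} (2008), 417--437.

\end{thebibliography}

\end{document}
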